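\documentclass[11pt,twoside,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,parskip,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\df}{\mathfrak d}
\newcommand{\mm}{\mathfrak m}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bu}{\mathbf u}
\newcommand{\E}{\mathbb E}
\newcommand{\dmu}{\,\mathrm d\mu}

\begin{document}

\title[Exponential mixing of all orders]{Exponential mixing of all orders and trimmed limit laws for conservative systems}
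\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 37A25, 37C40; Secondary: 37A50, 37D25, 37D30.}
\keywords{exponential mixing, multiple mixing, homoclinic tangency, prevalence, trimmed sum}

\begin{abstract}
Many limit theorems for smooth systems, including those for trimmed ergodic sums, assume exponential mixing of all orders. Dolgopyat, Kanigowski and Rodriguez Hertz asked whether this follows from ordinary exponential mixing. For smooth invariant measures we give a positive answer in two regimes. It is positive for every $C^{1+\theta}$ diffeomorphism unless stable directions are tangent to limits of unstable directions at almost every point. This covers all diffeomorphisms away from homoclinic tangencies. It is also positive outside a set of infinite codimension: for almost every small conservative $C^r$ diffeomorphism $\varphi$, no map $\varphi\circ T$ with $T$ of class $C^\infty$ is a counterexample. For all exponentially mixing conservative $C^{1+\theta}$ maps, we bound multiple correlations by a sequence summable over dyadic scales. The proofs compare deterministic orbits with noisy ones.
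\end{abstract}
\maketitle

\part{Results}

\section{Introduction}

The standard quantitative form of mixing for a map $T$ preserving a probability measure $\mu$ is the estimate
\begin{equation}\label{EM}
\left|\int f_0\cdot f_1\circ T^n\dmu-\int f_0\dmu\int f_1\dmu\right|\le Ce^{-\gamma n}\|f_0\|_{\Lip}\|f_1\|_{\Lip}.
\end{equation}
Limit theorems involve many times at once, and their proofs usually start from the analogous estimate for products of any number of observables. This property, \emph{exponential mixing of all orders}, gives the central limit theorem \cite{BG} and Poisson laws for visits to small balls \cite{DFL}. It also underlies the work of Auer and Liu \cite{AL} on ergodic sums with their largest terms removed: one of their four main theorems uses only \eqref{EM}, while the other three assume mixing of all orders.

Dolgopyat, Kanigowski and Rodriguez Hertz \cite[\S1.2]{DKRH} asked whether \eqref{EM} already implies exponential mixing of all orders. The difficulty appears with three observables at times $0,n,2n$. To apply \eqref{EM} one must merge two of them, and the Lipschitz norm of $f_0\cdot f_1\circ T^n$ grows fast enough to cancel the factor $e^{-\gamma n}$. The following is known.
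\begin{itemize}
\item Qualitatively there is no obstruction. Exponentially mixing conservative $C^{1+\theta}$ diffeomorphisms are Bernoulli \cite{DKRH}, and every invertible mixing transformation is mixing of all orders \cite{OAI}. Neither statement gives a rate.
\item Exponential mixing of all orders holds when one knows more about the mechanism of mixing, for instance exponential equidistribution of unstable leaves \cite{Dol,DFL} or a spectral gap for an ambient semisimple group \cite{BEG}.
\item For general invariant measures the answer is negative, by examples of Bassols Cornudella and Castro. For SRB measures, Castro obtained the central limit theorem from \eqref{EM} without passing through higher orders. See the introduction of \cite{MO} for both results.
\item The closest earlier result is due to Maldonado and O'Hare \cite{MO}. They show that an exponentially mixing SRB measure is exponentially mixing of all orders, provided that its Pesin sets have exponential tails. This hypothesis prescribes a rate of convergence in the Oseledets theorem.
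\end{itemize}

In this paper we treat smooth invariant measures, and \eqref{EM} is the only rate we assume. Theorem~\ref{mainthm} answers the question under a qualitative transversality condition, which can be checked on a single open set. Theorem~\ref{genthm} answers it with no geometric condition, for all members of almost every family of maps. Theorem~\ref{dinithm} gives a weaker rate of multiple mixing for every conservative $C^{1+\theta}$ map satisfying \eqref{EM}. We do not settle the question for every individual map; see Remark~\ref{openrem}.

The common idea is that a small amount of noise makes the problem easy. If the orbit receives random kicks of size $e^{-\epsilon n}$ at both ends of a gap of length $n$, then everything before and after the gap is summarized by two functions with Lipschitz norm $e^{O(\epsilon n)}$, and \eqref{EM} applies. It remains to remove the noise. For Theorems~\ref{mainthm} and~\ref{dinithm} we do this by shadowing, in a form that also compares measures. Shadowing fails near tangencies, but a determinant identity shows that the total failure along $n$ steps is $O(n)$. For Theorem~\ref{genthm}, the fine scales of a fixed random diffeomorphism supply the noise.

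Several ingredients have precedents. Shadowing by means of a right inverse of the linearized orbit equation is classical \cite{CLP}; here it plays the role of the fake center-stable foliations of \cite{DKRH,MO}. The recursive deletion of gaps in Section~\ref{LD} is an orbit-dependent version of the Cantor-type blocking of \cite{MPR}. Perturbations supported near non-recurrent orbits are a basic tool in prevalence \cite{HK}, and iterates of a fixed random map are also studied in \cite{DFO}.

Section~\ref{ST} contains the statements. Section~\ref{DF} introduces the defect of an orbit segment. Section~\ref{DC} decouples the two sides of a gap and proves Theorem~\ref{dinithm}. Section~\ref{LD} gives a large deviation estimate, from which Theorem~\ref{mainthm} is deduced in Section~\ref{TF}. Section~\ref{RP}, which is independent of Sections~\ref{DF}--\ref{TF}, proves Theorem~\ref{genthm}.

We use the following conventions.
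\begin{itemize}
\item $\|f\|_{\Lip}$ is the sum of $\sup|f|$ and the Lipschitz constant of $f$.
\item Time intervals $I=[a,b]$ consist of integers, and $|I|=b-a+1$.
\item The letters $C,c$ denote positive constants that may change from line to line. Numbered constants are fixed.
\end{itemize}

\section{Multiple mixing}\label{ST}

Let $M$ be a closed connected Riemannian manifold of dimension $d$, and let $\mu$ be a probability measure with a smooth positive density $\varrho$. A map $T:M\to M$ is \emph{conservative} if it preserves $\mu$. It need not be invertible. Fix $\theta\in(0,1]$. For functions $f_0,\dots,f_{m-1}$ and times $0\le n_0<\dots<n_{m-1}$, put $g_i=n_i-n_{i-1}$ and
$$
\Cor=\int\prod_{i=0}^{m-1}f_i\circ T^{n_i}\dmu-\prod_{i=0}^{m-1}\int f_i\dmu .
$$

\begin{definition}
The map $T$ is exponentially mixing if \eqref{EM} holds for some $C,\gamma>0$. It is exponentially mixing of all orders if for every $m\ge2$ there are $C,\gamma_m>0$ such that
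$$
|\Cor|\le Ce^{-\gamma_m\min_i g_i}\prod_i\|f_i\|_{\Lip}.
$$
\end{definition}

By mollification, using a $C^\kappa$ norm in place of the Lipschitz norm changes only the constants.

A conservative $C^1$ map has Jacobian at least $1$ with respect to $\mu$, so its derivative is invertible. If it is ergodic, the Oseledets theorem gives, at almost every $x$, the subspaces $V^{\le0}(x)$ and $V^{<0}(x)$ of vectors with non-positive and with negative forward Lyapunov exponent. We write $h$ for the sum of the positive exponents. For a diffeomorphism, $E^u(x)$ denotes the sum of the corresponding Oseledets spaces.

\begin{definition}[Transverse family]\label{TFdef}
Let $V$ be either $V^{\le0}$ or $V^{<0}$, and let $k$ be its codimension. A transverse family is a closed subset $\cC$ of the bundle of tangent $k$-planes such that
\begin{enumerate}[(i)]
\item every fiber $\cC_x$ is non-empty, and $DT(\cC)\subset\cC$;
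\item for a set of $x$ of positive measure, every $W\in\cC_x$ satisfies $W\cap V(x)=\{0\}$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{mainthm}
Let $T$ be an exponentially mixing conservative $C^{1+\theta}$ map with a transverse family. Then $T$ is exponentially mixing of all orders.
\end{theorem}

A diffeomorphism is \emph{away from tangencies} if it is not a $C^1$ limit of diffeomorphisms having a homoclinic tangency.

\begin{corollary}\label{cases}
An exponentially mixing conservative $C^{1+\theta}$ map $T$ is exponentially mixing of all orders in each of the following cases.
\begin{enumerate}[(a)]
\item $T$ is a diffeomorphism with a dominated splitting $E\oplus F$, where $E$ has no positive and $F$ no negative exponent. This includes every partially hyperbolic diffeomorphism whose center is one-dimensional, or has no two exponents of opposite signs.
\item $T$ is a diffeomorphism away from tangencies.
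\item $T$ is a diffeomorphism, and over some open set $U$ there is a relatively closed subset of $TU$ which contains $E^u(x)$ for almost every $x\in U$, and meets $V^{\le0}(x)$ only in $0$ for a set of $x\in U$ of positive measure.
\item $T$ has no negative exponent.
\end{enumerate}
\end{corollary}

\begin{remark}
Case (c) requires neither domination nor invariance of cones. It is enough that $E^u$ and $V^{\le0}$ lie in disjoint closed cones on one ball, however small. The proof of (c) shows that a diffeomorphism giving a negative answer must have tangencies almost everywhere: for almost every $x$ there are Oseledets regular points $x_n\to x$ such that $E^u(x_n)$ converges to a plane meeting $V^{\le0}(x)$ nontrivially.
\end{remark}

The second theorem allows such tangencies.

\begin{definition}[Thin class]
A class $\cK$ of conservative Lipschitz maps is thin if the following holds for all $L,\epsilon>0$. The members of $\cK$ with Lipschitz constant at most $L$ form a countable union of sets, each of which has $\delta$-nets of cardinality $\exp(O(\delta^{-\epsilon}))$ in the uniform distance as $\delta\to0$.
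\end{definition}

A family depending H\"older continuously on finitely many parameters is thin. So is the class of \emph{all} conservative $C^\infty$ maps, because a bounded set in $C^s$ has $\delta$-nets of cardinality $\exp(O(\delta^{-d/s}))$ \cite{KT}. Let $\Diff^r_\mu(M)$ be the group of conservative $C^r$ diffeomorphisms.

\begin{theorem}\label{genthm}
Let $d\ge2$ and $r\in\mathbb N$. Every neighborhood of the identity in $\Diff^r_\mu(M)$ carries a probability measure $\mathbb P$ with the following property. For every thin class $\cK$, and for $\mathbb P$-almost every $\varphi$, each exponentially mixing map of the form $\varphi\circ T$ with $T\in\cK$ is exponentially mixing of all orders, with a rate $\gamma_m$ independent of $m$.
\end{theorem}

\begin{remark}
The null set does not depend on $T$. Thus one arbitrarily small perturbation moves a whole family, with any number of parameters, off the set of counterexamples. This is the sense in which that set has infinite codimension. In particular, almost every coset $\varphi\Diff^\infty_\mu(M)$ contains no counterexample.
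\end{remark}

It is pointed out in \cite{DKRH} that the method there gives no quantitative bound on multiple correlations. The next result supplies one, with no further hypothesis.

\begin{theorem}\label{dinithm}
Let $T$ be an exponentially mixing conservative $C^{1+\theta}$ map. For every $m\ge2$ there are numbers $e_m(k)\ge0$ with $\sum_{k\ge0}e_m(k)\le C$ such that
$$
|\Cor|\le\sum_{i=1}^{m-1}e_m\bigl(\lfloor\log_2g_i\rfloor\bigr)\prod_{i=0}^{m-1}\|f_i\|_{\Lip}.
$$
Here $C$ depends only on $M,\mu,\theta,m$, a bound for the $C^{1+\theta}$ norm of $T$, and the constants in \eqref{EM}.
\end{theorem}

We finish with the consequence for trimmed sums. Let $f\ge0$ be $C^\kappa$ on $M\setminus\{x^*\}$, and suppose that $f(x)d(x,x^*)^{\alpha d}$ extends to a $C^\kappa$ function near $x^*$ with value $R>0$ at $x^*$. Assume that $x^*$ is slowly recurrent in the sense of \cite[Definition 4]{AL}, as almost every point is. Let $S_N^k$ be the sum $\sum_{n<N}f\circ T^n$ without its $k$ largest terms. Put $c_f=R(B_d\varrho(x^*))^\alpha$, where $B_d$ is the volume of the unit ball in $\mathbb R^d$.

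\begin{corollary}
Consider a $C^\kappa$ exponentially mixing map covered by Theorem~\ref{mainthm} or Theorem~\ref{genthm}, and let $k=k(N)\to\infty$ with $k=o(N)$.
\begin{enumerate}[(i)]
\item If $\alpha>1$, $k$ is nondecreasing and $k/(\log N)^\epsilon\to\infty$ for some $\epsilon>0$, then $S_N^k/(N^\alpha k^{1-\alpha})\to c_f/(\alpha-1)$ almost everywhere.
\item If $\alpha>1/2$ and $K\ge0$ is fixed, then for suitable $a_N$ the variables $(S_N^K-a_N)/N^\alpha$ converge in distribution to a non-degenerate limit.
\item If $\alpha>1/2$, then for suitable $a_N$ the variables $(S_N^k-a_N)/(c_fN^\alpha k^{1/2-\alpha})$ converge in distribution to $\mathcal N(0,2\alpha/(2\alpha-1))$.
\end{enumerate}
\end{corollary}

Indeed, these are the conclusions of \cite[Theorems 8, 12 and 15]{AL}, whose remaining hypothesis is exponential mixing of all orders.

\begin{remark}\label{openrem}
We do not decide the question of \cite{DKRH} for an individual map without a transverse family, even in class $C^\infty$. The perturbations in Theorem~\ref{genthm} have arbitrarily high, but finite, smoothness. Unlike \cite{MO}, we do not treat dissipative systems.
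\end{remark}

\part{Proofs}

\section{The defect of an orbit segment}\label{DF}

After a conformal change of the metric, we assume from now on that $\mu$ is the Riemannian volume. In Sections~\ref{DF}--\ref{TF}, $T$ is an exponentially mixing conservative $C^{1+\theta}$ map and $x_j=T^jx$.

For an interval $I=[a,b]$, the linearized orbit equation is the operator
$$
\cL_I:\bigoplus_{a\le j\le b}T_{x_j}M\to\bigoplus_{a<j\le b}T_{x_j}M,\qquad(\cL_I\bu)_j=u_j-DT(u_{j-1}).
$$
It is onto, so $H_I=\cL_I\cL_I^*$ is positive definite. Moreover $\|H_I\|\le C$. Define
$$
\df(I)=\log^+\|H_I^{-1}\|,\qquad\Psi(I)=\log\det H_I,
$$
both being $0$ if $a=b$. We call $\df(I)$ the \emph{defect}, and write $\df(x,I)$ when the point matters. It measures how much a small error in the orbit equation must be amplified in order to be corrected. For $a<t\le b$ put
$$
\Delta(I,t)=\Psi([a,t-1])+\Psi([t,b])-\Psi(I).
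$$

\begin{lemma}[Properties of the defect]\label{defect}
There is a constant $C_1$ such that the following hold.
\begin{enumerate}[(a)]
\item If $I'\subset I$, then $\df(I')\le\df(I)$.
\item $e^{\Psi(I)}=\det\sum_{0\le j<|I|}(D_{x_a}T^j)^*D_{x_a}T^j$, and $0\le\Psi(I)\le C_1|I|$.
\item $\Delta(I,t)\ge-C_1$ for all $t$, and $\max_t\Delta(I,t)\ge\df(I)-\log|I|-C_1$.
\item If $d(x_j,y_j)\le\varepsilon$ for all $j\in I$, then $|e^{-\df(x,I)}-e^{-\df(y,I)}|\le C_1\varepsilon^\theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
The matrix $H_{I'}$ is a principal submatrix of $H_I$, which gives (a).

For (b), let $B$ be the column with entries $D_{x_a}T^j$, $1\le j<|I|$. Then $\cL_I=U[-B\mid\Id]$, where $U$ is block triangular with identity blocks on the diagonal. Hence $\det H_I=\det(\Id+BB^*)=\det(\Id+B^*B)\ge1$. The upper bound follows from $\|H_I\|\le C$.

For (c), note that $H_I$ is block tridiagonal. Deleting its $t$-th block row and column leaves $H_{[a,t-1]}\oplus H_{[t,b]}$. Jacobi's identity therefore gives
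$$
e^{\Delta(I,t)}=\det(H_I^{-1})_{tt}.
$$
All eigenvalues of the $d\times d$ block $(H_I^{-1})_{tt}$ are at least $\|H_I\|^{-1}\ge c$. So its determinant is at least $c\max(1,\|(H_I^{-1})_{tt}\|)$. Finally, $\|H_I^{-1}\|\le\operatorname{tr}H_I^{-1}\le d|I|\max_t\|(H_I^{-1})_{tt}\|$.

For (d), we may assume that $\varepsilon$ is small, and identify the tangent spaces at $x_j$ and $y_j$ by parallel transport. The two matrices $H_I$ then differ by $O(\varepsilon^\theta)$ in norm, and so do their least eigenvalues.
\end{proof}

Part (c) says that cutting at a large defect increases the total value of $\Psi$, while (b) bounds this total. We record the consequence. Put
$$
w(I)=\max\bigl(\df(I),|I|^{1/2}\bigr).
$$
Fix a large constant $\ell_0$. Given $x$ and $n$, we build the \emph{cutting tree} with root $[0,n-1]$ as follows. A node $I=[a,b]$ with $|I|\le\ell_0$ is a leaf. Otherwise it is \emph{internal}, and its children are $[a,t-1]$ and $[t,b]$. The cut point $t$ maximizes $\Delta(I,t)$ if $\df(I)\ge|I|^{1/2}$, and bisects $I$ if not.

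\begin{lemma}[Total defect]\label{tree}
There is a constant $C_2$ such that, for every $x$ and $n$,
$$
\sum_{I\text{ internal}}w(I)\le C_2n.
$$
\end{lemma}

\begin{proof}
Let $\Theta(I)=\Psi(I)+2|I|^{1/2}$, and consider the change in $\sum\Theta$ when an internal node is replaced by its children. If $\df(I)\ge|I|^{1/2}$, it is at least $\df(I)-\log|I|-C_1$. Otherwise it is at least $0.8|I|^{1/2}-C_1$. For large $\ell_0$ it is thus at least $w(I)/2$ in both cases. At the root $\Theta\ge0$, and the sum over the leaves is at most $(C_1+2)n$.
\end{proof}

\section{Decoupling across a gap}\label{DC}

We give $M^{n+1}$ the product metric. For a bounded function $\Phi\ge0$ on it, let $\Phi^\varepsilon(\by)$ be the supremum of $\Phi$ over the open ball $B(\by,\varepsilon)$, and let
$$
\langle\Phi\rangle=\int\Phi(x_0,\dots,x_n)\dmu(x).
$$

\begin{lemma}[Comparison of orbit measures]\label{shadow}
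Let $n\ge1$, $D\ge0$ and $\varepsilon>0$ be such that $\zeta=ne^D\varepsilon^\theta$ is sufficiently small. For $1\le j\le n$ let $T_j=\tau_j\circ T$, where $\tau_j$ is at $C^1$ distance $O(\varepsilon^2)$ from the identity. Let $\mm'$ be the law of $(y_0,\dots,y_n)$, where $y_0$ has law $\mu$ and $y_j=T_jy_{j-1}$. Then for every bounded Borel $\Phi\ge0$,
$$
\int_{\{\df([0,n])\le D\}}\Phi(x_0,\dots,x_n)\dmu\le(1+O(\zeta))\int\Phi^\varepsilon\,\mathrm d\mm'.
$$
\end{lemma}

\begin{proof}
Let $\mm$ be the law of $(x_0,\dots,x_n)$, and let $E\subset M^{n+1}$ be the set of $T$-orbits with defect at most $D$.

Step 1: Straightening the set of orbits.

Fix $\bx\in E$ and use the coordinates $\bu\mapsto(\exp_{x_j}u_j)_j$ for $|\bu|\le4\varepsilon$. They distort distances, and the measure $\mu$ in the variable $u_0$, by a factor $1+O(\varepsilon)$. Write $\cL,H$ for the operators of $\bx$ on $[0,n]$. The right inverse $\cL^+=\cL^*H^{-1}$ has norm at most $e^D$, and $\Pi=\Id-\cL^+\cL$ is the orthogonal projection onto the $d$-dimensional space $\ker\cL$. Set
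$$
\cF(\bu)_j=u_j-\exp_{x_j}^{-1}T_j\exp_{x_{j-1}}u_{j-1},\qquad\Xi(\bu)=\Pi\bu+\cL^+\cF(\bu).
$$
Since $|\cF(0)|=O(n\varepsilon^2)$ and $\|D\cF-\cL\|=O(\varepsilon^\theta)$, we have
$$
\|D\Xi-\Id\|=O(\zeta/n),\qquad|\Xi(\bu)-\bu|=O(\zeta\varepsilon),\qquad\det D\Xi=1+O(\zeta).
$$
In particular, $\Xi$ is a diffeomorphism onto its image, which contains the ball of radius $3\varepsilon$. As $\cL\Xi=\cF$, the point $\bu$ is an orbit of $(T_j)$ exactly when $\Xi(\bu)\in\ker\cL$, and then $\Xi(\bu)=\Pi\bu$.

The maps $\bu\mapsto(u_0,\cF(\bu))$ and $\bu\mapsto(\Pi\bu,\cF(\bu))=(\Pi,\cL)\Xi(\bu)$ have Jacobians $1$ and $(1+O(\zeta))\sqrt{\det H}$. Their second components agree. So on $\{\cF=0\}$ the change of variables $u_0\mapsto\Pi\bu$ has Jacobian $(1+O(\zeta))\sqrt{\det H}$. Thus $\Xi$ carries $\mm'$ to a measure on $\ker\cL$ with density $(1+O(\zeta))/\sqrt{\det H}$. Taking all $\tau_j$ to be the identity gives the same conclusion for $\mm$.

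Step 2: Measures of balls.

Let $\by\in B(\bx,\varepsilon)$ be an orbit of $T$ or of $(T_j)$. By Step 1, $\by$ lies within $O(\zeta\varepsilon)$ of $\ker\cL$. Hence both $\mm(B(\by,\varepsilon))$ and $\mm'(B(\by,\varepsilon))$ equal $(1+O(\zeta))B_d\varepsilon^d/\sqrt{\det H}$. In particular,
$$
0<\mm(B(\by,\varepsilon))\le(1+O(\zeta))\,\mm'(B(\bx,\varepsilon)).
$$
By Fubini's theorem,
\begin{align*}
\int_E\Phi\,\mathrm d\mm&=\int_E\int_{B(\bx,\varepsilon)}\frac{\Phi(\bx)}{\mm'(B(\bx,\varepsilon))}\,\mathrm d\mm'(\by)\,\mathrm d\mm(\bx)\\
&\le(1+O(\zeta))\int\Phi^\varepsilon(\by)\frac{\mm(E\cap B(\by,\varepsilon))}{\mm(B(\by,\varepsilon))}\,\mathrm d\mm'(\by),
\end{align*}
where $0/0$ is read as $0$. The last ratio is at most $1$.
\end{proof}

With $\gamma$ as in \eqref{EM}, we now fix
$$
b_0=\frac{\gamma}{8(d+1)},\qquad c_0=\frac{\theta b_0}{8},\qquad K=\max\Bigl(1,\frac2{\theta b_0}\Bigr).
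$$
For large $g$, the number $\varepsilon=e^{-b_0g}$ satisfies
\begin{equation}\label{small}
e^{g/K+1}\varepsilon^\theta\le e^{-2c_0g}.
\end{equation}

\begin{proposition}[Decoupling]\label{decouple}
There is $g_0$ with the following property. Let $0\le s<t\le n$, with $g=t-s\ge g_0$ and $n\le g^2$, and put $\varepsilon=e^{-b_0g}$. Then for all bounded Borel $F,G\ge0$,
$$
\int_{\{\df([0,n])\le g/K+1\}}F(x_0,\dots,x_s)G(x_t,\dots,x_n)\dmu\le(1+e^{-c_0g})\langle F^\varepsilon\rangle\langle G^\varepsilon\rangle.
$$
\end{proposition}

The error here is multiplicative. This matters in Section~\ref{LD}, where $F$ and $G$ describe exponentially rare events.

\begin{proof}
Choose smooth vector fields $X_1,\dots,X_p$ spanning every tangent space, and a random vector $v\in\mathbb R^p$ with a smooth compactly supported density. Put $\delta=\varepsilon^2$ and $\tau(x)=\exp_x(\delta\sum v_iX_i(x))$. This is a diffeomorphism at $C^1$ distance $O(\delta)$ from the identity. The vector $\sum v_iX_i(x)$ has a density depending smoothly on $x$, so $\tau(x)$ has a density $\mathsf p(x,\cdot)$ with $\|\mathsf p\|_{\Lip}=O(\delta^{-d-1})$. Since $\tau$ has Jacobian $1+O(\delta)$, we also have $\int\mathsf p(x,y)\dmu(x)=1+O(\delta)$.

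Apply Lemma~\ref{shadow} with $\tau_{s+1},\tau_t$ independent copies of $\tau$ and all other $\tau_j$ equal to the identity. By \eqref{small}, $\zeta\le g^2e^{-2c_0g}$. After averaging over the two copies, the left side of the proposition is at most
$$
(1+O(\zeta))\int\phi\cdot\psi\circ T^{g-1}\dmu,
$$
where
\begin{align*}
\phi(z)&=\int F^\varepsilon(x_0,\dots,x_s)\,\mathsf p(x_{s+1},z)\dmu(x),\\
\psi(z)&=\int\mathsf p(z,y)\,G^\varepsilon(y,Ty,\dots,T^{n-t}y)\dmu(y).
\end{align*}
These functions have integrals $\langle F^\varepsilon\rangle$ and $(1+O(\delta))\langle G^\varepsilon\rangle$. Their Lipschitz norms are at most $C\delta^{-d-1}$ times their integrals. Since $e^{-\gamma g}\delta^{-2d-2}=e^{-\gamma g/2}$, the result follows from \eqref{EM}.
\end{proof}

\begin{proposition}[Reduction to the defect]\label{reduce}
For every $m\ge2$ there is $C$ such that
$$
|\Cor|\le C\prod_i\|f_i\|_{\Lip}\sum_{i=1}^{m-1}\Bigl(e^{-c_0g_i}+\mu\bigl\{\df([0,mg_i])>g_i/K\bigr\}\Bigr).
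$$
\end{proposition}

\begin{proof}
By multilinearity we may assume $f_i\ge0$ and $\|f_i\|_{\Lip}\le1$, and by invariance $n_0=0$. Let $g$ be the largest gap. We may suppose $g\ge\max(g_0,m)$, since otherwise the bound is trivial. Then $n_{m-1}\le mg\le g^2$.

Let $F$ and $G$ be the products of the observables before and after this gap. They take values in $[0,1]$, and $F^\varepsilon\le F+m\varepsilon$; the same holds for $G$ and $1-F$. Proposition~\ref{decouple}, applied to the pairs $(F,G)$ and $(1-F,G)$, gives
$$
\left|\int FG\dmu-\langle F\rangle\langle G\rangle\right|\le Ce^{-c_0g}+\mu\bigl\{\df([0,mg])>g/K\bigr\}.
$$
Repeat the argument for $\langle F\rangle$ and $\langle G\rangle$. Each gap is used once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dinithm}]
Put $p(k)=\mu\{\df([0,m2^{k+1}])>2^k/K\}$. By Proposition~\ref{reduce} and Lemma~\ref{defect}(a), we may take $e_m(k)=C(e^{-c_02^k}+p(k))$. It remains to bound $\sum p(k)$, and we may restrict to $k$ with $m2^{k+1}\ge\ell_0$.

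Fix $x$ and $n$. Count the pairs $(s,k)$ such that $J=[s,s+m2^{k+1}]$ lies in $[0,n-1]$ and $\df(J)>2^k/K$. The smallest node $I$ of the cutting tree containing $J$ is internal, its cut separates the endpoints of $J$, and $Kw(I)>2^k$. So a given node accounts for at most
$$
\sum_{2^k<Kw(I)}m2^{k+1}\le4mKw(I)
$$
pairs. By Lemma~\ref{tree} there are at most $4mKC_2n$ pairs in total. Integrating in $x$ and letting $n\to\infty$ gives $\sum p(k)\le4mKC_2$. All constants used depend only on the data listed in the theorem.
\end{proof}

\section{Large deviations}\label{LD}

To improve summability to exponential decay we need to control the orbits with atypical statistics. Their defects may be large at every scale, so Proposition~\ref{decouple} cannot be applied at prescribed gaps. Instead we select a positive proportion of the atypical times to which it applies repeatedly.

\begin{proposition}[Frequent visits to a small set]\label{visits}
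For every $\epsilon>0$ there is $q>0$ such that every closed set $A$ with $\mu(A)<q$ satisfies, for some $C,c>0$ and all $n$,
$$
\mu\bigl\{x:\#\{0\le t<n:x_t\in A\}\ge\epsilon n\bigr\}\le Ce^{-cn}.
$$
\end{proposition}

\begin{proof}
Put $\epsilon'=\epsilon/2$ and $\nu=\epsilon'2^{-3KC_2/\epsilon'}$, and choose $q$ with $(2q)^\nu\le1/4$. Given $A$, take $\ell\ge\max(\ell_0,g_0)$ so large that $\eta=\sum_{i>\ell}e^{-c_0\sqrt i}$ is less than $1$ and the closed $\eta$-neighborhood of $A$ has measure less than $q$. We will enlarge $\ell$ once more in Step 2.

For a finite set $J\subset\ell\mathbb Z$, let $[J]$ be the smallest interval containing it. A \emph{block} of $J$ is a set $J'$ of two or more consecutive elements, and $g(J')$ is its largest gap. Call $t\in\{0,\ell,\dots,(N-1)\ell\}$ \emph{marked} if $x_t\in A$.

Step 1: Selection.

Suppose that $x$ has at least $\epsilon'N$ marked times. We claim that there is a set $J$ of at least $\nu N$ marked times such that
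\begin{equation}\label{split}
g(J')\ge Kw([J'])\quad\text{for every block $J'$ of $J$.}
\end{equation}
Consider the cutting tree of $[0,N\ell-1]$. To each internal node $I$ with cut point $t$ and $Kw(I)>\ell$, attach the two zones
$$
[t-Kw(I),\,t)\qquad\text{and}\qquad[t,\,t+Kw(I)).
$$
Choose one of the two by a fair coin, independently for different nodes, and delete the marked times in it.

A marked time lying in zones of $k$ nodes survives with probability $2^{-k}$. The zones of $I$ contain at most $3Kw(I)/\ell$ multiples of $\ell$. By Lemma~\ref{tree}, the sum of $k$ over the marked times is at most $3KC_2N$. By Jensen's inequality the expected number of survivors is at least $\nu N$. Let $J$ be the set of survivors for an outcome attaining this bound.

If $J'$ is a block of $J$, the smallest node $I\supset[J']$ is internal, and its cut separates two consecutive elements of $J'$. Their distance is at least $\ell$. If $Kw(I)>\ell$, it is also at least $Kw(I)$, since one zone was emptied. As $w(I)\ge w([J'])$, this proves \eqref{split}.

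Step 2: The probability of a given selection.

Fix $J$ such that $g(J')\ge|[J']|^{1/2}$ for all blocks $J'$. Put
$$
\eta_J=\sum_{i>\max(|[J]|,\ell)}e^{-c_0\sqrt i}\le\eta .
$$
Let $E_J$ be the closed set of $x$ satisfying
$$
d(x_t,A)\le\eta_J\quad(t\in J),\qquad\df(x,[J'])\le g(J')/K+\eta_J\quad(J'\text{ a block of }J).
$$
We show by induction on $\#J$ that
\begin{equation}\label{product}
\mu(E_J)\le2^{\#J-1}q^{\#J}.
\end{equation}
For a single time this holds by the choice of $\ell$. Translating $J$ does not change $\mu(E_J)$, so assume $[J]=[0,n]$. Split $J$ into $J_1$ and $J_2$ at a largest gap, from $s$ to $t=s+g$. Then $n\le g^2$ and $g\ge\ell$. Also $|[J]|>\max(|[J_i]|,\ell)$, whence
$$
\eta_{J_i}\ge\eta_J+e^{-c_0g},\qquad i=1,2.
$$
Let $F$ and $G$ be the indicators of the compact sets of segments $(x_0,\dots,x_s)$ and $(x_t,\dots,x_n)$ with $x\in E_J$.

Suppose that the orbit of $y$ is $\varepsilon$-close on $[0,s]$ to that of some $x\in E_J$, where $\varepsilon=e^{-b_0g}$. Every block $J'$ of $J_1$ has $\df(x,[J'])\le g/K+1$. By Lemma~\ref{defect}(d) and \eqref{small}, if $\ell$ is large, then
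$$
\df(y,[J'])\le\df(x,[J'])+e^{-c_0g}.
$$
The distances to $A$ increase by at most $\varepsilon\le e^{-c_0g}$. Hence $y\in E_{J_1}$, and $\langle F^\varepsilon\rangle\le\mu(E_{J_1})$. In the same way $\langle G^\varepsilon\rangle\le\mu(E_{J_2})$. Proposition~\ref{decouple} gives $\mu(E_J)\le2\mu(E_{J_1})\mu(E_{J_2})$, proving \eqref{product}.

Step 3: Conclusion.

A set $J$ selected in Step 1 satisfies the assumption of Step 2, and $x\in E_J$. There are at most $2^N$ possible sets $J$. So the points with at least $\epsilon'N$ marked times have measure at most $2^N(2q)^{\nu N}\le2^{-N}$.

Finally, let $n\ge\ell$ and $N=\lceil n/\ell\rceil$. If an orbit makes $\epsilon n$ visits to $A$ before time $n$, then some residue class modulo $\ell$ contains at least $\epsilon'N$ of them. By invariance this has probability at most $\ell2^{-N}$.
\end{proof}

\begin{corollary}\label{subadd}
Let $u_n$ be upper semicontinuous functions with $|u_n|\le Bn$ and $u_{n+n'}\le u_n+u_{n'}\circ T^n$. Let $\lambda$ be the almost sure limit of $u_n/n$. Then for every $\epsilon>0$ there are $C,c>0$ with
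$$
\mu\{u_n>(\lambda+\epsilon)n\}\le Ce^{-cn}.
$$
\end{corollary}

\begin{proof}
The limit exists and is constant by Kingman's theorem. Take $q$ from Proposition~\ref{visits} for the frequency $\epsilon/(6B)$. Choose $p$ so that the closed set $A=\{u_p\ge(\lambda+\epsilon/3)p\}$ has measure less than $q$. Splitting $[0,n-1]$ into blocks of length $p$ and averaging over the $p$ offsets gives
$$
u_n\le\frac1p\sum_{t<n}u_p\circ T^t+O(p)\le(\lambda+\epsilon/3)n+2B\,\#\{t<n:x_t\in A\}+O(p).
$$
The claim follows from Proposition~\ref{visits}.
\end{proof}

\section{Transverse families}\label{TF}

\begin{proof}[Proof of Theorem~\ref{mainthm}]
Write $\Psi_n=\Psi([0,n-1])$. We prove exponential bounds for the deviations of $\Psi_n/n$ from $2h$, and then use Lemma~\ref{defect}(c).

Step 1: Upper deviations.

At a regular point take an orthonormal basis $(v_i)$ adapted to the Oseledets filtration. Lemma~\ref{defect}(b) and Hadamard's inequality give
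$$
e^{\Psi_n}\le\prod_i\sum_{j<n}|DT^jv_i|^2=e^{2hn+o(n)}.
$$
By Lemma~\ref{defect}(c), the continuous functions $\Psi_n+C_1$ are subadditive. Corollary~\ref{subadd} yields, for every $\epsilon>0$,
\begin{equation}\label{upper}
\mu\{\Psi_n>(2h+\epsilon)n\}\le Ce^{-cn}.
\end{equation}

Step 2: Lower deviations.

Let $\cC$ be the transverse family, and put
$$
u_n(x)=-\min_{W\in\cC_x}\log\bigl|\det(D_xT^n|_W)\bigr|.
$$
These functions are upper semicontinuous because $\cC$ is closed, and subadditive because $DT(\cC)\subset\cC$. Also $|u_n|\le Cn$.

Take a regular point $x$ as in Definition~\ref{TFdef}(ii). By compactness of $\cC_x$, the projections $W\to T_xM/V(x)$, $W\in\cC_x$, have determinants bounded away from zero. The projection $T_{x_n}M\to T_{x_n}M/V(x_n)$ does not increase volumes. Hence, uniformly in $W$,
$$
\bigl|\det(D_xT^n|_W)\bigr|\ge c(x)\,\bigl|\det\bigl(D_xT^n:T_xM/V(x)\to T_{x_n}M/V(x_n)\bigr)\bigr|=e^{hn+o(n)}.
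$$
Such points have positive measure, so the constant $\lim u_n/n$ is at most $-h$.

If $\sigma_i$ are the singular values of $D_xT^n$, Lemma~\ref{defect}(b) gives $e^{\Psi_{n+1}}\ge\prod_i(1+\sigma_i^2)\ge e^{-2u_n}$. By Corollary~\ref{subadd},
\begin{equation}\label{lower}
\mu\{\Psi_{n+1}<(2h-\epsilon)n\}\le Ce^{-cn}.
\end{equation}

Step 3: The defect.

Fix $\epsilon>0$. Outside a set of exponentially small measure, we have $\Psi([0,n])\ge(2h-\epsilon)n$ and
$$
\Psi(I)\le2h|I|+\epsilon n\quad\text{for all }I\subset[0,n].
$$
Indeed, the last bound is automatic for $|I|\le\epsilon n/C_1$, and follows from \eqref{upper} for each of the $O(n^2)$ longer intervals. Then $\Delta([0,n],t)\le3\epsilon n+2h$ for all $t$. By Lemma~\ref{defect}(c),
$$
\mu\{\df([0,n])>4\epsilon n\}\le Ce^{-cn}.
$$
Insert this in Proposition~\ref{reduce}, with $n=mg_i$ and $4\epsilon=1/(mK)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cases}]
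In case (a), domination makes every exponent of $E$ strictly smaller than every exponent of $F$. So $E$ equals $V^{\le0}$ or $V^{<0}$, and we take $\cC_x=\{F(x)\}$. In the partially hyperbolic case, group the center with the stable or the unstable bundle according to the signs of its exponents.

For (b) we use \cite[Proposition 3.4]{LVY}. For a diffeomorphism away from tangencies, the support of every ergodic measure has a dominated splitting $E^1\oplus E^2\oplus E^3$ with $\dim E^2\le1$, negative exponents on $E^1$ and positive exponents on $E^3$. Since $\mu$ has full support, this reduces (b) to (a).

In case (c), let $\cC$ be the support of the image of $\mu$ under $x\mapsto E^u(x)$. It is compact and invariant. Its projection to $M$ is closed and has full measure, so all fibers are non-empty. Each of its planes is a limit of planes $E^u(x_n)$ with $x_n$ in any prescribed set of full measure. Hence its planes over $U$ lie in the given closed set, and $\cC$ is a transverse family.

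In case (d), $V^{<0}=\{0\}$ and we take $\cC_x=\{T_xM\}$.
\end{proof}

\section{Random perturbations}\label{RP}

This section proves Theorem~\ref{genthm}. We construct $\varphi$ from independent random displacements at all dyadic scales. An orbit that never returns to the same small cell meets a fresh displacement at every step, so it behaves like a Markov chain. We first show that close returns are rare.

\begin{lemma}[Close returns]\label{returns}
Let $\hat T$ be an exponentially mixing conservative Lipschitz map. There are $C,c_1>0$ such that $\mu\{x:d(\hat T^kx,x)\le\rho\}\le C\rho^{c_1}$ for all $k\ge1$ and $\rho>0$.
\end{lemma}

\begin{proof}
For small $\sigma$, take a partition of unity $(\phi_i)$ consisting of $O(\sigma^{-d})$ functions supported in balls of radius $\sigma$. Take $\psi_i\ge0$ equal to $1$ on the $\sigma$-neighborhood of the support of $\phi_i$, with $\int\psi_i\dmu=O(\sigma^d)$. All Lipschitz norms can be taken to be $O(1/\sigma)$. By \eqref{EM},
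\begin{equation}\label{ret}
\mu\{d(\hat T^kx,x)\le\sigma\}\le\sum_i\int\phi_i\cdot\psi_i\circ\hat T^k\dmu\le C\sigma^d+Ce^{-\gamma k}\sigma^{-d-2}.
\end{equation}
Let $L\ge2$ bound the Lipschitz constant of $\hat T$, let $\rho$ be small, and put $k_0=\lceil\log(1/\rho)/(8\log L)\rceil$. If $k\ge k_0$, set $k'=k$. Otherwise let $k'$ be a multiple of $k$ in $[k_0,2k_0)$. In the second case $d(\hat T^kx,x)\le\rho$ implies $d(\hat T^{k'}x,x)\le L^{k'}\rho$. So in both cases it implies $d(\hat T^{k'}x,x)\le L^2\rho^{3/4}$. Apply \eqref{ret} to $k'$, with $\sigma=\max(L^2\rho^{3/4},e^{-\gamma k_0/(2d+2)})$.
\end{proof}

We now define $\mathbb P$. Choose a smooth triangulation of $M$ such that each closed simplex lies in a chart carrying $\mu$ to Lebesgue measure. For large $j$ put
$$
\rho=2^{-j},\qquad a=\rho^{2r+3}.
$$
The \emph{cells} of level $j$ are the open dyadic cubes of side $\rho$, in these charts, that are contained in the corresponding $d$-simplex. They are disjoint, have measure $\rho^d$, and cover all of $M$ except a set of measure $O(\rho)$.

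In a cell $Z$, with coordinates $y$ centered at its midpoint, take a smooth cutoff $\chi$ that vanishes within $\rho^2$ of $\partial Z$ and equals $1$ at distance at least $2\rho^2$ from $\partial Z$. Its derivatives of order $k$ can be taken to be $O(\rho^{-2k})$. For $v\in[-1,1]^d$, define a vector field by
$$
X_v^i=\frac1{d-1}\sum_k\partial_k\bigl(\chi\cdot(v_iy_k-v_ky_i)\bigr).
$$
It is divergence free, equals $v$ where $\chi$ is locally $1$, and has $C^r$ norm $O(\rho^{-2r-2})$.

Choose independent uniform vectors $v_Z\in[-1,1]^d$ for all cells of all levels. Let $\varphi_j$ be the time-$a$ map of $X_{v_Z}$ on each cell $Z$ of level $j$, and the identity elsewhere. It is conservative, preserves each cell, and is at $C^r$ distance $O(\rho)$ from the identity. At distance at least $3\rho^2$ from $\partial Z$ it is the translation by $av_Z$. For large $j_0$ the limit
$$
\varphi=\lim_{J\to\infty}\varphi_J\circ\dots\circ\varphi_{j_0}
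$$
exists in $C^r$ and lies in the prescribed neighborhood of the identity. All partial compositions have Lipschitz constant at most $2$. Let $\mathbb P$ be the law of $\varphi$.

Fix a level $j$, the vectors of all other levels, and a conservative map $T'$ with Lipschitz constant at most $L$. Write
$$
\varphi\circ T'=R\circ\varphi_j\circ S,
$$
where $R$ consists of the levels above $j$, and $S$ of $T'$ and the levels below $j$. Let $\E_j$ denote expectation over level $j$. The \emph{chain} starts with law $\mu$ and applies $R\circ\varphi_j\circ S$ with an independent copy of $\varphi_j$ at each step. Its transition operator is
$$
Pf=[Q(f\circ R)]\circ S,\qquad Qf=\E_j(f\circ\varphi_j).
$$
It preserves $\mu$, so it contracts $L^1$ and $L^\infty$.

Let $\xi:M\to[0,1]$ be an $O(\rho^{-2})$-Lipschitz function that vanishes outside the cells and within $3\rho^2$ of their boundaries, with $\mu\{\xi\ne1\}=O(\rho)$. On its support, $Qf$ is the average of $f$ over a cube of side $2a$. Therefore the operator $\tilde Pf=[\xi\,Q(f\circ R)]\circ S$ satisfies
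\begin{equation}\label{smooth}
\|\tilde Pf\|_{\Lip}\le Ca^{-1}\|f\|_\infty,\qquad\|\tilde Pf-Pf\|_{L^1}\le C\rho\|f\|_\infty .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{genthm}]
Step 1: A finite list of tests.

Fix integers $m,B,L\ge2$, and put $N=Bj$ and $\delta=a^2(2L)^{-N}$. Since $\delta$ is a fixed power of $\rho$, the $L$-Lipschitz members of $\cK$ form a countable union of sets having $\delta$-nets of cardinality $\exp(O(\rho^{-1/2}))$. Fix one such set $\cK'$, and a net $\mathcal T_j\subset\cK'$. Let $\mathcal G_j$ be a $\rho^{1/(2d)}$-net, for the uniform distance, in the unit ball of $\|\cdot\|_{\Lip}$. It too can be chosen of cardinality $\exp(O(\rho^{-1/2}))$.

For each $T'\in\mathcal T_j$ consider the following \emph{tests} $\Phi:M^{N+1}\to[-1,1]$.
\begin{enumerate}[(i)]
\item The indicator $\Phi_0$ of the event that $Sx_s$ and $Sx_t$ lie in the same cell of level $j$ for some $s<t<N$.
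\item The products $\prod_if_i(x_{n_i})$ of at most $m$ factors, with $f_i\in\mathcal G_j$ and $n_i\le N$.
\item The functions $\frac14u'(x_0)u(x_{n-1})$, where $1\le n\le N$ and
$$
u=\tilde P\bar\psi,\qquad u'=\tilde PP^{n-1}\bar\psi,\qquad\bar\psi=\psi-\int\psi\dmu .
$$
Here $\psi=f_0P^{k_1}(f_1\cdots P^{k_i}f_i)$ is any expression with at most $m$ factors from $\mathcal G_j$ and exponents at most $N$.
\end{enumerate}
There are $\exp(O(\rho^{-1/2}))$ pairs $(T',\Phi)$, and the tests do not depend on the vectors of level $j$.

Step 2: Concentration.

Let $Y_\Phi$ be the $\mu$-integral of $\Phi$ along the orbits of $\varphi\circ T'$. Changing one vector $v_Z$ of level $j$ affects only the orbits with $Sx_t\in Z$ for some $t<N$. These have measure at most $N\rho^d$, so $Y_\Phi$ changes by at most $2N\rho^d$. There are at most $\rho^{-d}$ cells, and $d\ge2$. McDiarmid's bounded differences inequality \cite{McD}, applied conditionally on the other levels, shows that
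\begin{equation}\label{conc}
|Y_\Phi-\E_jY_\Phi|\le\rho^{1/4}
\end{equation}
fails with probability at most $2\exp(-c\rho^{-3/2}/N^2)$. By the Borel--Cantelli lemma, almost surely \eqref{conc} holds for all pairs $(T',\Phi)$ and all large $j$. We fix a realization for which this is true for each of the countably many choices of $m,B,L,\cK'$.

Step 3: Comparison with the chain.

Let $T\in\cK$ be such that $\hat T=\varphi\circ T$ satisfies \eqref{EM}. Given $m$, put $\eta=\gamma/(4r+7)$, and choose $B\ge2m/\eta$, $L$ and $\cK'$ with $T\in\cK'$. Consider observables $f_0,\dots,f_{m-1}$ of Lipschitz norm at most $1$, at times $0=n_0<\dots<n_{m-1}$. Let $n$ be the largest gap, which we may assume to be large, and put $j=\lfloor\eta n\rfloor$. Then
$$
n_{m-1}\le N,\qquad e^{-\gamma n}a^{-2}\le\rho .
$$
At a cost of $O(\rho^{1/(2d)})$ we may assume $f_i\in\mathcal G_j$. Take $T'\in\mathcal T_j$ within $\delta$ of $T$. The orbits of any point under $\hat T$ and $\varphi\circ T'$ stay within $2a^2$ of each other up to time $N$.

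If $\Phi_0=1$ on the orbit of $x$ under $\varphi\circ T'$, then $d(\hat T^{s+1}x,\hat T^{t+1}x)=O(\rho)$ for some $s<t<N$. By Lemma~\ref{returns} and \eqref{conc},
$$
\E_jY_{\Phi_0}=O(N^2\rho^{c_1}+\rho^{1/4})=O(\rho^{c_2}),\qquad c_2=\min(c_1/2,1/4).
$$
For a fixed starting point, reveal $v_Z$ only when $Sx_t$ first enters $Z$. Until a cell is repeated, the revealed vectors are independent and uniform. This couples the orbit with the chain so that they agree whenever $\Phi_0=0$. Hence $\E_jY_\Phi$ differs from the chain expectation of $\Phi$ by $O(\rho^{c_2})$.

By \eqref{smooth}, the tests (ii) and (iii) have Lipschitz constant $O(1/a)$, so replacing $T'$ by $T$ in $Y_\Phi$ costs $O(a)$. Together with \eqref{conc}, this shows that for each of these tests
\begin{equation}\label{compare}
\int\Phi(x,\hat Tx,\dots,\hat T^Nx)\dmu=\E\,\Phi(\text{chain})+O(\rho^{c_2}).
\end{equation}

Step 4: Factorization.

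Write $g_i=n_i-n_{i-1}$. The chain expectation of $\prod f_i(x_{n_i})$ is
\begin{equation}\label{chain}
\int f_0P^{g_1}\bigl(f_1\cdots P^{g_{m-1}}f_{m-1}\bigr)\dmu .
\end{equation}
Let $\psi$ be the function to which $P^n$ is applied at the largest gap, and let $u,u'$ be as in (iii). Using \eqref{smooth}, \eqref{compare} and \eqref{EM} in turn, we obtain
\begin{align*}
\|P^n\bar\psi\|_{L^2}^2&=\int u'\,P^{n-1}u\dmu+O(\rho)\\
&=\int u'\cdot u\circ\hat T^{n-1}\dmu+O(\rho^{c_2})\\
&=\int u'\dmu\int u\dmu+O(e^{-\gamma n}a^{-2})+O(\rho^{c_2}).
\end{align*}
Since $\int u\dmu=O(\rho)$, the last line is $O(\rho^{c_2})$. We may therefore replace $P^n\psi$ by $\int\psi\dmu$ in \eqref{chain}, with error $O(\rho^{c_2/2})$. The result is the product of the chain expectations for the observables before and after the largest gap.

Apply \eqref{compare} to all three chain expectations. We find that $\int\prod f_i\circ\hat T^{n_i}\dmu$ factorizes across its largest gap, with error
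$$
O\bigl(\rho^{c_2/2}+\rho^{1/(2d)}\bigr)=O(e^{-cn}).
$$
The exponent $c$ depends on $\gamma,r,d$ and $c_1$, but not on $m$. Induction on $m$ completes the proof.
\end{proof}

\end{document}
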